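\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\begin{document}

\title[Black holes with positive cosmological constant]{A Penrose inequality and uniqueness theorems for rotating black holes with positive cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp Penrose inequality with angular momentum and charge for axisymmetric maximal initial data with positive cosmological constant, whose two horizons satisfy a least area condition. The proof allows an arbitrary stationary solution to serve as the model, and it shows that stationary solutions always satisfy the least area condition. Comparing two solutions in both directions, we obtain black hole uniqueness theorems with no smallness or analyticity hypothesis. Between two non-degenerate spherical horizons, a stationary axisymmetric electrovacuum is Kerr--Newman--de Sitter, and a five-dimensional stationary biaxisymmetric vacuum is Myers--Perry--de Sitter, Nariai limits included.
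\end{abstract}

\maketitle

\noindent\textsc{MSC (2020): 83C57, 53C21, 58E20, 30C62.}

\section{Introduction}

In what follows $n\in\{3,4\}$ and $M=[0,1]\times\mathbb S^{n-1}$, with boundary components $\Sigma_1,\Sigma_2$. The torus $\mathbb T^{n-2}$ acts on the sphere in the standard way, with $2\pi$-periodic generators $\eta_i$ (we write $\eta$ if $n=3$). The points with non-trivial isotropy form the \emph{southern} and the \emph{northern axis}. If $n=4$, then $\eta_1$ vanishes on the former and $\eta_2$ on the latter.

\subsection{Stationary Einstein--Maxwell system.}
We consider smooth $(n+1)$-dimensional solutions $(\gamma,F)$ of
\begin{equation}\label{eq:EM}
{\rm R}_{ab}-\tfrac12{\rm R}\,\gamma_{ab}+\Lambda\gamma_{ab}=2F_{ac}F_b{}^c-\tfrac12F_{cd}F^{cd}\gamma_{ab},\qquad dF=d{*F}=0,
\end{equation}
with $F=0$ if $n=4$. The cosmological constant is positive and is scaled to $\Lambda=n(n-1)/2$.

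\begin{definition}\label{def:region}
Let $\R\times\mathbb T^{n-2}$ act on a solution of~\eqref{eq:EM} preserving $\gamma$ and $F$, and let $\xi$ generate the first factor. Suppose that $M$ is equivariantly embedded as a spacelike hypersurface, and that
\begin{itemize}
\item[(i)] at each interior point of $M$ some linear combination of $\xi$ and the $\eta_i$ is timelike, and no orbit of $\xi$ meets the interior twice;
\item[(ii)] for $j=1,2$ there are constants $\Omega_j^i$ such that $\xi+\Omega^i_j\eta_i$ vanishes on $\Sigma_j$.
\end{itemize}
The union of the orbits through the interior of $M$ is called a \emph{stationary region}.
\end{definition}

Thus $\Sigma_1,\Sigma_2$ are the bifurcation surfaces of two non-degenerate Killing horizons. Ergoregions are allowed, and neither horizon is assumed to be of cosmological type.

When $F=0$ and $\xi$ is orthogonal to the slice, \eqref{eq:EM} is the static system studied by Borghini and Mazzieri~\cite{BM}. Following Boucher, Gibbons and Horowitz~\cite{BGH}, they use sharp area inequalities to characterize de Sitter space. We address the corresponding questions for black holes. For $\Lambda=0$, axisymmetric uniqueness is due to Carter, Robinson, Mazur and Bunting (see~\cite{CCH}) and, in five dimensions, to Morisawa and Ida~\cite{MI}. These proofs use that the area density of the orbits is harmonic, which is false for $\Lambda\neq0$.

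For $\Lambda>0$, static uniqueness is known under hypotheses on the maximum set of the potential~\cite{BCM}, and there are perturbative or conditional results for rotating black holes~\cite{Hintz,Fang}. The uniqueness of toric Einstein metrics on $\mathbb S^2\times\mathbb S^2$, due to Broder--Lafuente and to Li--Sun (see~\cite{BL}), covers static axisymmetric vacua with two equal surface gravities. The number of horizons has to be restricted, because static solutions with several black holes exist~\cite{LR,McC}.

\subsection{Setting and main results (case $n=3$).}
The \emph{Kerr--Newman--de Sitter solution}~\cite{Carter} is
\begin{gather}\label{eq:KN}
\gamma=-\frac{\Delta_r}{W}\,\alpha^2+\frac{\Delta_\vartheta\sin^2\vartheta}{W}\Big(a\,dt-\frac{r^2+a^2}{\Xi}d\phi\Big)^2+W\Big(\frac{dr^2}{\Delta_r}+\frac{d\vartheta^2}{\Delta_\vartheta}\Big),\qquad F=-d\Big(\frac{er}{W}\alpha\Big),\\
\alpha=dt-\frac{a\sin^2\vartheta}{\Xi}d\phi,\qquad \Delta_r=(r^2+a^2)(1-r^2)-2mr+e^2,\notag
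\end{gather}
where $\Delta_\vartheta=1+a^2\cos^2\vartheta$, $W=r^2+a^2\cos^2\vartheta$ and $\Xi=1+a^2$. Its stationary region lies between the two largest roots $0<r_-<r_+$ of $\Delta_r$, which are assumed simple. We include in the family the duality rotations of $F$ and the \emph{Nariai limits} $r_-=r_+$ (see~\cite{BoMa} and Subsection~\ref{sub:models}).

Our first result does not assume stationarity. Let $(M,g_0,k,E,B)$ be an axisymmetric solution of the constraint equations of~\eqref{eq:EM}, with ${\rm tr}\,k=0$ and minimal boundary. Let $J$ be its angular momentum, electromagnetic contribution included, and let $Q_e,Q_m$ be its charges.

\begin{assumption}\label{ass}
The sphere $\Sigma_1$ has least area among the invariant spheres homologous to it. The southern cap of $\Sigma_2$ of area $\frac12(|\Sigma_1|+|\Sigma_2|)$ has least area among the invariant discs with the same boundary and with centre on the southern axis.
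\end{assumption}

The first condition is the usual one for a black hole. The second is its counterpart for a cosmological horizon; in de Sitter space it says that half of a great sphere minimizes area. Some condition on $\Sigma_2$ is to be expected, in view of the counterexamples to Min-Oo's conjecture~\cite{BMN}. We shall prove that the canonical slice of every stationary region satisfies Assumption~\ref{ass}.

\begin{theorem}[Penrose Inequality]\label{thm:penrose}
Let $(M,g_0,k,E,B)$ satisfy Assumption~\ref{ass}. Consider any Kerr--Newman--de Sitter region with the same $|J|$ and $Q_e^2+Q_m^2$, and let $A_\pm$ and $\kappa_\pm$ be the areas and the surface gravities of its horizons. Then
\begin{equation}\label{eq:penrose}
\kappa_-A_-\log\frac{|\Sigma_1|}{A_-}+\kappa_+A_+\log\frac{|\Sigma_2|}{A_+}\leq0 .
\end{equation}
In particular, if $|\Sigma_1|\geq A_-$ then $|\Sigma_2|\leq A_+$. The slices $t={\rm const}$ of~\eqref{eq:KN} satisfy the hypotheses and give equality.
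\end{theorem}

A smaller cosmological horizon corresponds to a larger mass, so this is a lower bound for the mass in terms of black hole area, angular momentum and charge. For $\Lambda=0$ such a bound appears in the recent preprint~\cite{OA}, after partial results in~\cite{CN,KSW}. For $\Lambda>0$, the sharp inequalities of~\cite{GRS,BK} involve a single stable horizon.

\begin{theorem}[Uniqueness Theorem, case $n=3$]\label{thm:KN}
Every four-dimensional stationary region is isometric, together with its Maxwell field, to a member of the Kerr--Newman--de Sitter family.
\end{theorem}

\subsection{Setting and main result (case $n=4$).}
Put $\Xi_a=1+a^2$, $\Xi_b=1+b^2$, $W=r^2+a^2\cos^2\vartheta+b^2\sin^2\vartheta$, $\Delta_\vartheta=1+W-r^2$, $\alpha_1=d\phi^1/\Xi_a$ and $\alpha_2=d\phi^2/\Xi_b$. The \emph{Myers--Perry--de Sitter solution}~\cite{HHT} is
\begin{equation}\label{eq:MP}
\begin{split}
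\gamma={}&-\frac{\Delta_r}{W}\big(dt-a\sin^2\vartheta\,\alpha_1-b\cos^2\vartheta\,\alpha_2\big)^2+W\Big(\frac{dr^2}{\Delta_r}+\frac{d\vartheta^2}{\Delta_\vartheta}\Big)\\
&+\frac{\Delta_\vartheta\sin^2\vartheta}{W}\big(a\,dt-(r^2+a^2)\alpha_1\big)^2+\frac{\Delta_\vartheta\cos^2\vartheta}{W}\big(b\,dt-(r^2+b^2)\alpha_2\big)^2\\
&+\frac{1-r^2}{r^2W}\big(ab\,dt-b(r^2+a^2)\sin^2\vartheta\,\alpha_1-a(r^2+b^2)\cos^2\vartheta\,\alpha_2\big)^2,
\end{split}
\end{equation}
where $r^2\Delta_r=(r^2+a^2)(r^2+b^2)(1-r^2)-2mr^2$. Again we take the region between the two largest roots, and we include the Nariai limits.

\begin{theorem}[Uniqueness Theorem, case $n=4$]\label{thm:MP}
Every five-dimensional stationary region is isometric to a member of the Myers--Perry--de Sitter family.
\end{theorem}

\begin{remark}
Axial symmetry is a hypothesis throughout, so the static uniqueness problem without symmetry is not settled here. We do not treat degenerate horizons, the case $\Lambda<0$, or the equality case of~\eqref{eq:penrose} for non-stationary data.
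\end{remark}

\subsection{Strategy of the proof.}
The orbit space is a conformal rectangle, on which the equations couple a metric to a map into a space of nonpositive curvature. Since $\Lambda>0$, the Hamiltonian constraint is a convex condition on the pair formed by the map and the logarithm of the conformal factor. Integrating it against the area density of a stationary solution, we compare that solution with any data on the same rectangle. Convexity of the harmonic map energy is used in this way in~\cite{SZ}, and with a cosmological term, on a single horizon, in~\cite{BK}.

This comparison has two defects. Different data live on rectangles of different moduli. Moreover, as in~\cite{CN,KSW}, the boundary term is an average of the logarithm of the area element, and Jensen's inequality goes the wrong way. We remove both defects by pulling the data back with a holomorphic map which does not send horizons to horizons. We extend the data beyond the horizons, and prescribe the distance from the southern axis along the boundary of the image. This is a nonlinear Riemann--Hilbert problem. Its solution satisfies a pointwise lower bound for the area element.

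For uniqueness, we choose a model for which the weights in the resulting inequality equal those of the given solution. The two comparisons then add up to zero.

\subsection{Summary.}
Section~\ref{sec:conf} reduces the problem to Theorem~\ref{thm:conf}, from which the results above are deduced in Section~\ref{sec:after}. Section~\ref{sec:int} contains the integral inequality. Theorem~\ref{thm:conf} is proved in Sections~\ref{sec:tight} and~\ref{sec:proof}.

\section{A conformal formulation on the orbit space}\label{sec:conf}

\subsection{The reduced equations.}\label{sub:red}
We recall the standard reduction~\cite{Carter,CCH,Maison,MI}. The twist scalars of the Killing fields, and the functions $F(\xi,\eta)$ and ${*F}(\xi,\eta)$, are constant and vanish on the axes. Hence, off the axes,
\[
\gamma=H_{ij}(d\phi^i-\omega^idt)(d\phi^j-\omega^jdt)+X^{-1}(-\rho^2dt^2+g),\qquad X=\det H .
\]
Here $q=g/X$ is the quotient metric of the two-dimensional orbit space, and $\rho>0$ by Definition~\ref{def:region}-(i). The $g$-length of a curve is the area of the corresponding invariant hypersurface of a slice $t={\rm const}$, divided by $(2\pi)^{n-2}$.

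If $n=3$, there are \emph{potentials} $\chi,\psi,Y$ such that $d\chi=\iota_\eta F$, $d\psi=\iota_\eta{*F}$, and $\theta=dY+2(\chi\,d\psi-\psi\,d\chi)$ is the twist form $\pm{*}(\eta\wedge d\eta)$. The map $\Phi=(X,Y,\chi,\psi)$ takes values in the complex hyperbolic plane $\cN$, with metric
\[
G=\frac{dX^2+\theta^2}{2X^2}+\frac{2(d\chi^2+d\psi^2)}{X}.
\]
If $n=4$, the potentials are defined by $dY_i={*}(\eta_1\wedge\eta_2\wedge d\eta_i)$, and
\[
\Phi=\frac1X\begin{pmatrix}1&-Y^{\sf T}\\-Y&XH+YY^{\sf T}\end{pmatrix}\in\cN=SL(3,\R)/SO(3),\qquad G=\tfrac14{\rm tr}(\Phi^{-1}d\Phi)^2 .
\]
In both cases the Lagrangian for $\Phi$ and the metric $-\rho^2dt^2+g$ is ${\rm R}-|d\Phi|^2-2U(\Phi)$, with $U=\Lambda/X$. If $K$ is the Gauss curvature of $g$, the field equations read
\begin{equation}\label{eq:sys}
\begin{aligned}
K&=\tfrac12|d\Phi|_g^2+U,&\qquad \Delta_g\rho&=-2U\rho,\\
\nabla^2\rho&=\rho\,\big((K-2U)g-\Phi^*G\big),&\qquad \dv_g(\rho\nabla\Phi)&=\rho\,{\rm grad}\,U .
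\end{aligned}
\end{equation}

The target $\cN$ is a symmetric space of nonpositive curvature, and $\log U$ is a positive multiple of a Busemann function. So $\log U$ is convex. It is affine along a geodesic only if the potentials are constant on it.

A linear change of the $\eta_i$, or a change of the integration constants in the potentials, acts by an isometry of $\cN$ and multiplies $X$ and $g$ by a constant. We call this a \emph{gauge change}; it preserves~\eqref{eq:sys}. The transvections along geodesics with constant potentials are gauge changes. So are the \emph{rescalings} $\eta_i\mapsto\lambda_i\eta_i$, $\lambda_i>0$, which act by
\begin{equation}\label{eq:scale}
(Y,\chi,\psi)\mapsto(\lambda^2Y,\lambda\chi,\lambda\psi),\qquad (Y_1,Y_2)\mapsto(\lambda_1^2\lambda_2Y_1,\lambda_1\lambda_2^2Y_2).
\end{equation}

\subsection{A unifying formalism.}
Near a point of an axis or of $\pa M$, the exponential map normal to the orbit linearizes the isotropy group, which is generated by a rotation, a boost, or both. Invariant functions are therefore smooth functions of the squared radii of the corresponding planes and of any remaining coordinate. Since $q^{-1}(du,dv)=\gamma^{-1}(du,dv)$ for invariant $u,v$, the metric $q$ extends smoothly by reflection across the four sides of the orbit space. Uniformizing the resulting torus, we identify the orbit space with a rectangle:
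\[
Q=[0,\ell]\times[0,\pi],\qquad g=e^{2s}(dx^2+dy^2).
\]
The horizons $\Sigma_1,\Sigma_2$ are $\{x=0\}$, $\{x=\ell\}$, and the axes $\Gamma_S,\Gamma_N$ are $\{y=0\}$, $\{y=\pi\}$.

The potentials are even in $y$. Their differentials are $O(y)$, and the twist form of the field vanishing on $\Gamma_S$ is $O(y^2)$. So they are constant on $\Gamma_S$ and, when normalized to vanish there, they satisfy
\begin{equation}\label{eq:axis}
\begin{aligned}
n=3:&\quad X/y^2\text{ is continuous and positive},&&\chi,\psi=O(y^2),&&Y=O(y^4);\\
n=4:&\quad H_{11}/y^2,\ H_{22}\text{ are continuous and positive},&&H_{12},Y_2=O(y^2),&&Y_1=O(y^4).
\end{aligned}
\end{equation}
Setting $X_S=X$ if $n=3$ and $X_S=H_{11}\sqrt{H_{22}}$ if $n=4$, we also have
\begin{equation}\label{eq:cone}
X_S/(y\,e^s)\longrightarrow\beta_S\qquad\text{as }y\to0,
\end{equation}
where $2\pi\beta_S$ is the cone angle. The same holds at $\Gamma_N$, with $\pi-y$ in place of $y$, the indices $1,2$ exchanged, and a constant $\beta_N$. In a stationary region $\beta_S=\beta_N=1$. A rescaling multiplies these constants by $\lambda_1,\lambda_2$, or both by $\lambda$ if $n=3$.

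\begin{definition}
By \emph{data} we mean a triple $(Q,s,\Phi)$ with the following properties. The functions $s-\log\sin y$, $H_{ij}$ and the potentials are smooth on $Q$ and even across the axes. Conditions~\eqref{eq:axis}, \eqref{eq:cone} hold at both axes with positive constants $\beta_S,\beta_N$. Finally, $s_x=0$ on the horizons and
\begin{equation}\label{eq:constraint}
K\geq\tfrac12|d\Phi|_g^2+U .
\end{equation}
We normalize the potentials to vanish on $\Gamma_S$, and call their values on $\Gamma_N$ the \emph{charges}.

Let $L_1,L_2$ be the $g$-lengths of the horizons and $d_S,d_N$ the $g$-distances from the axes. The data are \emph{tight} if the axes are at distance $\min(L_1,L_2)$, and $d_S=\frac12(L_1+L_2)$ at some point of a longest horizon.

A \emph{solution} consists of data, even across the horizons, and a function $\rho$ such that~\eqref{eq:sys} holds and $\rho/(\sin y\,\sin(\pi x/\ell))$ is smooth, positive and even across all sides.
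\end{definition}

The \emph{fluxes} $\mu_1,\mu_2,\mu_S,\mu_N$ of a solution are the integrals of $|\nabla\rho|$ over $\Sigma_1,\Sigma_2,\Gamma_S,\Gamma_N$, computed in the flat metric. On $\Sigma_j$ we have $\nabla^2\rho=0$, so $|\nabla\rho|_g$ is a constant $\kappa_j$. It is the surface gravity, and $\mu_j=\kappa_jL_j$.

\subsection{The models.}\label{sub:models}
In~\eqref{eq:KN}, $\rho$ is a constant multiple of $\sqrt{\Delta_r\Delta_\vartheta}\sin\vartheta$. Write $v=r_-+r_+$, $p=r_-r_+$ and $\Delta_r=(r_+-r)(r-r_-)(r^2+vr-c)$. Comparing coefficients, and integrating in the conformal coordinates $\int dr/\sqrt{\Delta_r}$, $\int d\vartheta/\sqrt{\Delta_\vartheta}$, we find
\begin{equation}\label{eq:fluxKN}
\begin{gathered}
v^2-p+c=1-a^2,\qquad pc=a^2+e^2,\qquad 2m=v(p+c),\\
(\mu_1,\mu_2,\mu_S,\mu_N)\ \propto\ (r_-^2+vr_--c,\ r_+^2+vr_+-c,\ \Xi,\ \Xi).
\end{gathered}
\end{equation}
In~\eqref{eq:MP}, $\rho$ is a multiple of $r\sqrt{\Delta_r\Delta_\vartheta}\sin\vartheta\cos\vartheta$. With $R=r^2$ and $r^2\Delta_r=(R_+-R)(R-R_-)(R-R_0)$, we get
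\begin{equation}\label{eq:fluxMP}
\begin{gathered}
R_0+R_-+R_+=1-a^2-b^2,\qquad R_0R_-R_+=a^2b^2,\\
(\mu_1,\mu_2,\mu_S,\mu_N)\ \propto\ (R_--R_0,\ R_+-R_0,\ \Xi_a,\ \Xi_b).
\end{gathered}
\end{equation}
In both cases $r_+<1$ and $m>0$, and in the first $2mr>e^2$ for $r\geq r_-$. So $H$ is at least its de Sitter value, and it is positive definite off the axes.

Substitute $2r=r_++r_--(r_+-r_-)\cos\varsigma$ and divide $\rho$ by $r_+-r_-$. Then $g,\Phi,\rho$ depend smoothly on the parameters up to $r_-=r_+$. This defines the Nariai limits. For them $s$ and $\Phi$ do not depend on $x$, we have $\rho=\sin(\pi x/\ell)\rho_0(y)$, and the formul\ae\ for the fluxes still hold. We call all these solutions the \emph{models}.

\subsection{A conformal version of the main results.}

\begin{theorem}[Comparison-Rigidity Theorem]\label{thm:conf}
\leavevmode
\begin{itemize}
\item[(i)] Every solution is tight.
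\item[(ii)] Let $(Q,s,\Phi,\rho)$ be a solution and let $(Q',s',\Phi')$ be tight data with the same charges. Then
\begin{equation}\label{eq:main}
\mu_1\log\frac{L_1'}{L_1}+\mu_2\log\frac{L_2'}{L_2}\ \leq\ \mu_S\log\frac{\beta_S'}{\beta_S}+\mu_N\log\frac{\beta_N'}{\beta_N}.
\end{equation}
\item[(iii)] Let $\cS$ be a solution and $\cK$ a rescaled model with the same charges. If~\eqref{eq:main} is an equality for both orderings of $\cS$ and $\cK$, then they agree up to a conformal bijection of the rectangles, a gauge change and a constant factor in $\rho$.
\end{itemize}
\end{theorem}

\section{Proof of Theorems~\ref{thm:penrose}, \ref{thm:KN} and~\ref{thm:MP} after Theorem~\ref{thm:conf}}\label{sec:after}

\subsection{The Penrose inequality.}
Let $q$ be the quotient metric of $(M,g_0)$, $X=|\eta|^2$ and $g=Xq$. Doubling across the axes and uniformizing the annulus gives the rectangle $Q$. The momentum and Gauss constraints provide potentials which satisfy~\eqref{eq:axis}, have charges $(8J,2Q_m,2Q_e)$ up to signs, and obey
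\[
|k|^2\geq\frac{|\theta|_q^2}{2X^2},\qquad |E|^2+|B|^2\geq\frac{|d\chi|_q^2+|d\psi|_q^2}{X},
\]
see~\cite{CC}. The formula for the scalar curvature of a circle bundle gives ${\rm R}_{g_0}\leq2XK-\frac12|d\log X|_q^2$. Since ${\rm R}_{g_0}=2\Lambda+|k|^2+2|E|^2+2|B|^2$, inequality~\eqref{eq:constraint} follows. Minimality of the boundary means $s_x=0$ there, and Assumption~\ref{ass} says that the data are tight.

After a duality rotation and a choice of orientation, the model has the same charges. All cone angles equal $2\pi$ and $\mu_j=\kappa_jL_j$, so~\eqref{eq:main} is~\eqref{eq:penrose}. The slices $t={\rm const}$ of the model are maximal, and they are tight by Theorem~\ref{thm:conf}-(i). \qed

\subsection{The range of the fluxes.}

\begin{lemma}\label{le:flux}
Let $(Q,s,\Phi,\rho)$ be a solution. If $n=3$, then $\mu_S+\mu_N\geq\mu_1+\mu_2$. Equality holds if and only if the charges vanish, and then the potentials vanish identically.

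If $n=4$, put $\bar\mu=\frac13(\mu_1+\mu_2+\mu_S+\mu_N)$. Then $\mu_S\geq\bar\mu$ and $\mu_N\geq\bar\mu$, with equality if and only if $Y_1$, respectively $Y_2$, vanishes on $\Gamma_N$.
\end{lemma}

\begin{proof}
Let $\mathfrak b=-\log X$ and $c=1$ if $n=3$. Let $\mathfrak b=\log H^{11}$ and $c=\frac23$ if $n=4$. The function $\mathfrak b$ is convex on $\cN$, in the second case because $H^{11}$ is a diagonal entry of $\Phi^{-1}$. Moreover $\langle d\mathfrak b,d\log U\rangle=2c$. By~\eqref{eq:sys},
\[
\dv\big(\rho\nabla(\mathfrak b\circ\Phi)\big)+c\,\Delta\rho=\rho\,{\rm tr}\,\nabla^2\mathfrak b(d\Phi,d\Phi)\geq0 .
\]
The integral of the left-hand side is $\mu_S+\mu_N-\mu_1-\mu_2$ if $n=3$, and $2(\mu_S-\bar\mu)$ if $n=4$. Suppose that it vanishes. If $n=3$, the potentials are constant. If $n=4$, the column $(H^{1j}Y_j,H^{11},H^{12})$ of $\Phi^{-1}$ has constant direction, and evaluating at $\Gamma_S$ gives $H_{12}\equiv0$ and $Y_1\equiv0$.

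Conversely, suppose that the charges in question vanish. By~\eqref{eq:scale}, the rescaling by $\lambda$, respectively by $(\lambda_1,\lambda_2)=(\lambda^2,\lambda^{-1})$, preserves all charges. Applying~\eqref{eq:main} to the solution and its rescalings with $\lambda>1$ and $\lambda<1$, we obtain the equality. The case of $\mu_N$ is symmetric.
\end{proof}

\subsection{The uniqueness theorems.}
Let $\cS$ be the solution given by a stationary region, labelled so that $\mu_1\leq\mu_2$. We first choose the model.

\emph{Case $n=3$.} Put $S_\pm=(\mu_2\pm\mu_1)/(\mu_S+\mu_N)$, so that $0\leq S_-<S_+\leq1$. By~\eqref{eq:fluxKN}, a model has these same ratios when
\[
c=\tfrac12(1-a^2-S_+\Xi),\qquad v^2-p=C:=c+S_+\Xi,\qquad (C+p)(C-3p)=S_-^2\Xi^2 .
\]
As long as $c\geq0$ we have $C>S_-\Xi$, and the last equation has a unique root $p\in(0,C/3]$, continuous in $a$. It yields $0<r_-\leq r_+$, with $r_-^2+vr_--c=\Xi(S_+-S_-)>0$. The quantity $e^2=pc-a^2$ is nonnegative at $a=0$ and nonpositive when $c=0$. Let $a_1\geq0$ be its first zero. Each $a\in[0,a_1]$ gives a model.

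If $S_+=1$, all charges vanish by Lemma~\ref{le:flux}. Otherwise the charges are non-zero for $\cS$ and for all these models. The ratio $|Y|:(\chi^2+\psi^2)$ on $\Gamma_N$ is $0:1$ for $a=0$ and $1:0$ for $a=a_1$, so for some $a$ it equals that of $\cS$. A duality rotation, a choice of orientation and a rescaling then give a rescaled model $\cK$ with the charges of $\cS$ and with $\beta_S=\beta_N$.

\emph{Case $n=4$.} Put $\alpha_S=\mu_S-\bar\mu\geq0$ and $\alpha_N=\mu_N-\bar\mu\geq0$. By continuity, there is $x\in[0,\min(\alpha_S,\alpha_N)]$ with
\[
x(x+\mu_1)(x+\mu_2)=(x+\bar\mu)(\alpha_S-x)(\alpha_N-x).
\]
The numbers
\[
(R_0,R_-,R_+,a^2,b^2)=(x,\ x+\mu_1,\ x+\mu_2,\ \alpha_S-x,\ \alpha_N-x)/(x+\bar\mu)
\]
satisfy~\eqref{eq:fluxMP}, so they define a model whose fluxes are proportional to those of $\cS$. By Lemma~\ref{le:flux}, the same charges vanish for both. Changing the signs of the $\eta_i$ and rescaling, we obtain $\cK$ with the charges of $\cS$.

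\emph{Conclusion.} In both cases, the inequalities~\eqref{eq:main} for $(\cS,\cK)$ and for $(\cK,\cS)$ are opposite to each other, up to a positive factor. Both are then equalities, and Theorem~\ref{thm:conf}-(iii) applies.

The triple $(g,\Phi,\rho)$ determines $d\omega^i$ and $F$. So the universal covers of the complements of the axes are isometric, by a map which is linear in $(t,\phi^i)$. Each $\eta_i$ is determined up to sign by vanishing on an axis with cone angle $2\pi$. Hence the isometry descends to the complements of the axes. It preserves the unit normal $N$ of the slices $t={\rm const}$, and so the smooth Riemannian metric $\gamma+2N^\flat\otimes N^\flat$. It therefore extends smoothly across the axes. \qed

\section{An integral inequality}\label{sec:int}

In this section all operations refer to the flat metric of $Q$. Fix a solution $(Q,s,\Phi,\rho)$. A \emph{competitor} is a pair $(\tilde s,\tilde\Phi)$ on the same rectangle such that
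\begin{itemize}
\item $\delta=\tilde s-s$ is Lipschitz on $Q$, and $\tilde\Phi$ is locally Lipschitz on $Q\setminus(\Gamma_S\cup\Gamma_N)$;
\item \eqref{eq:axis} and~\eqref{eq:cone} hold with constants $\tilde\beta_S,\tilde\beta_N$, and the potentials of $\tilde\Phi$ and $\Phi$ agree on the axes;
\item $-\Delta\tilde s\geq\frac12|d\tilde\Phi|^2+U(\tilde\Phi)e^{2\tilde s}$ weakly, which is~\eqref{eq:constraint}.
\end{itemize}
Let $\Phi_t=\exp_\Phi(tV)$ be the geodesic homotopy from $\Phi$ to $\tilde\Phi$, and set
\[
\mathcal E(t)=\tfrac12|d\Phi_t|^2+U(\Phi_t)e^{2s+2t\delta},\qquad \cG=\mathcal E(1)-\mathcal E(0)-\mathcal E'(0).
\]
For a unit vector $v$, the norm of the Jacobi field $d\Phi_t(v)$ is convex in $t$. So the first term of $\mathcal E$ contributes at least $\frac12(|d\tilde\Phi(v)|-|d\Phi(v)|)^2$ to $\cG$. The second term has convex logarithm. Writing $U(\tilde\Phi)e^{2\tilde s}=e^\varkappa U(\Phi)e^{2s}$, we obtain
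\begin{equation}\label{eq:gap}
\cG\ \geq\ \tfrac12\big(|d\tilde\Phi(v)|-|d\Phi(v)|\big)^2+Ue^{2s}(e^\varkappa-1-\varkappa)\ \geq\ 0 .
\end{equation}

\begin{proposition}\label{prop:int}
Every competitor satisfies
\[
\int_{\Sigma_1\cup\Sigma_2}|\nabla\rho|\,\delta+\int_Q\rho\,\cG\ \leq\ \mu_S\log\frac{\tilde\beta_S}{\beta_S}+\mu_N\log\frac{\tilde\beta_N}{\beta_N}.
\]
\end{proposition}

\begin{proof}
By~\eqref{eq:sys} we have $-\Delta\delta\geq\cG+\mathcal E'(0)$ and
\[
\rho\,\mathcal E'(0)=\rho\langle\nabla V,d\Phi\rangle+\rho e^{2s}\big(dU(V)+2U\delta\big)=\dv\big(\rho\langle V,\nabla\Phi\rangle\big)-\delta\,\Delta\rho .
\]
Let $\zeta_\ep(y)$ vanish within distance $\ep$ of the axes, equal $1$ beyond distance $2\ep$, and be linear in between. Testing with $\rho\zeta_\ep$ gives
\[
\int_Q\nabla\delta\cdot\nabla(\rho\zeta_\ep)+\int_Q\zeta_\ep\,\delta\,\Delta\rho\ \geq\ \int_Q\rho\zeta_\ep\,\cG-\int_Q\rho\,\zeta_\ep'\,\langle V,\Phi_y\rangle .
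\]
Since $\nabla(\rho\zeta_\ep)\to\nabla\rho$ boundedly, the left-hand side tends to $-\int_{\pa Q}|\nabla\rho|\,\delta$.

To compute the last term at a point near $\Gamma_S$, apply the rescaling that makes the diagonal entries of $H$ equal to $1$ there. By~\eqref{eq:axis}, as $y\to0$ the rescaled potentials and off-diagonal entries of both maps tend to zero. The rescaled vector $y\Phi_y$ tends to $2\,\pa/\pa(\log H_{11})$. The points with diagonal $H$ and zero potentials form a flat totally geodesic subspace, with metric $\frac14\sum(d\log H_{ii})^2+\frac14(d\log X)^2$. Hence, by~\eqref{eq:cone},
\[
\lim_{y\to0}y\langle V,\Phi_y\rangle=\lim_{y\to0}\log(\tilde X_S/X_S)=\delta+\log(\tilde\beta_S/\beta_S)
\]
uniformly in $x$. The same holds at $\Gamma_N$. As $\ep\to0$ the integrals of $|\nabla\rho|\,\delta$ over the axes cancel, and the claim follows.
\end{proof}

\section{Horizons minimize length}\label{sec:tight}

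Here we prove Theorem~\ref{thm:conf}-(i). By~\eqref{eq:sys}, for a $g$-orthonormal pair $e,e^\perp$,
\begin{equation}\label{eq:sub}
\nabla^2\rho(e,e)+K\rho=\rho\,|d\Phi(e^\perp)|^2\geq0 .
\end{equation}
If each axis is collapsed to a point, $(Q,g)$ becomes a compact length space, so minimizing curves exist. Off the axes they are geodesics. Since the horizons are geodesics, a minimizing arc which avoids the axes either lies in a horizon or meets the horizons at most at its endpoints. Near $\Gamma_S$ we have $d_S\asymp y^2$ and $\rho=O(y)$, and similarly near $\Gamma_N$. We write $\sigma$ for $g$-arc length.

\begin{lemma}\label{le:L}
The distance $L$ between the axes equals $\min(L_1,L_2)$.
\end{lemma}

\begin{proof}
There is nothing to prove unless some minimizer $c$ between the axes lies in the interior $Q^\circ$. Along $c$ we have $\frac{d}{d\sigma}(e^{2s}\dot x)=s_x$, which is bounded, and $|e^{2s}\dot x|\leq e^s\to0$ at $\Gamma_S$. As $\sigma=O(y^2)$, this gives $e^s\dot x=O(y)$. So near the axis $c$ is a graph with $dx/dy=O(y)$. It does not start at a corner. Indeed, at $x=0$ say, the bound $s_x=O(x)$ would give $\sup_{[0,y]}x\leq Cy^2\sup_{[0,y]}x$.

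The metric $\hat g=\rho^{-2}g$ is smooth across the axes, away from the horizons. The $\hat g$-curvature of $c$ is $\pm d\rho(e^\perp)$, which is bounded because $\rho_x$ and $dx/dy$ are $O(y)$. So $c$ and its mirror image form a closed $C^{1,1}$ curve. For small $|t|$, the $\hat g$-parallel curves $c_t$ join the two axes and fill a neighbourhood of $c$.

These curves move with normal $g$-speed $\rho$, as in~\cite{Gal,Bre}. Their $g$-curvature $k$ satisfies $\pa_t\,d\sigma=\rho k\,d\sigma$ and $\pa_tk=-\rho_{\sigma\sigma}-(K+k^2)\rho$. With~\eqref{eq:sub} this gives
\[
\pa_t(k/\rho)=-k^2-|d\Phi(e^\perp)|^2\leq0 .
\]
Hence no $c_t$ is longer than $c$, and all of them are minimizers. The closed set $\{d_S+d_N=L\}$ is thus open in $Q^\circ$, and so it is all of $Q$. A minimizer through an interior point of a horizon is that horizon, and the lemma follows.
\end{proof}

\begin{lemma}\label{le:dS}
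On $\Sigma_j$ we have $d_S=\min(\sigma,\,L+L_j-\sigma)$, where $\sigma$ is measured from $\Gamma_S$.
\end{lemma}

\begin{proof}
The inequality $\leq$ is clear. The points $P\in\Sigma_j$ at which $d_S|_{\Sigma_j}$ is touched from below by a smooth function are dense, so it is enough to consider such a point. Let $c:[0,\sigma_1)\to Q$ be the part of a minimizer from $P$ to $\Gamma_S$ before it first meets an axis. If $c$ runs along $\Sigma_j$, we are done. Otherwise it is transversal to $\Sigma_j$, so along $c$ we have $\rho(0)=0<\rho'(0)$. Also $\rho''+K\rho\geq0$ by~\eqref{eq:sub}.

Let $I(u,v)=\int(u'v'-Kuv)\,d\sigma$. Move $P$ along $\Sigma_j$ with unit speed, and let $u_0\geq0$ be a function supported near $0$, with $u_0(0)>0$ equal to the normal component of this motion. Let $\varphi$ equal $1$ on the support of $u_0$ and vanish near $\sigma_1$. Integration by parts gives
\[
I(u_0,\rho\varphi)\leq-u_0(0)\rho'(0)<0,\qquad I(\rho\varphi,\rho\varphi)\leq\int\rho^2\varphi'^2\,d\sigma .
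\]
Since $\rho^2\leq C(\sigma_1-\sigma)$, a logarithmic cutoff makes the last integral less than $A^{-2}$, for any given $A>0$. Take the variation with normal component $u=u_0+A\rho\varphi$. As $\Sigma_j$ is a geodesic, the second derivative of length is $I(u,u)$, which tends to $-\infty$ as $A\to\infty$. These lengths bound $d_S|_{\Sigma_j}$ from above and agree with it at $P$. This contradicts the choice of $P$.
\end{proof}

Taking $\sigma=\frac12(L_1+L_2)$ on a longest horizon proves Theorem~\ref{thm:conf}-(i).

\section{Proof of Theorem~\ref{thm:conf}-(ii), (iii)}\label{sec:proof}

Reflecting both rectangles if necessary, we assume $L:=L_1'\leq L_2'$. We put $T_*=\frac12(L_1'+L_2')$ and let $P\in\Sigma_2'$ satisfy $d_S(P)=T_*$. The bound $d_S\leq\min(\sigma,L+L_2'-\sigma)$ shows that $P$ lies at arc length $T_*$ from the southern axis. Until Subsection~\ref{sub:ineq} we suppose $L<L_2'$.

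\subsection{Extension beyond the horizons.}
Consider three arcs: $\Sigma_1'$, and the two parts into which $P$ cuts $\Sigma_2'$. The first minimizes length between the axes. The others minimize length from $P$ to an axis, the northern one because $d_N(P)\geq d_S(P)-L=L_2'-T_*$.

On each arc the second variation $\int e^{s'}(\nu_y^2+s'_{xx}\nu^2)\,dy$ is thus nonnegative, with a Dirichlet condition at $P$. It is the radial part of a smooth quadratic form on a sphere or a cap. Its first eigenfunction $\nu$ is smooth, even at the axes and positive except at $P$, and
\[
\nu_{yy}+s'_y\nu_y\leq s'_{xx}\nu .
\]
To each arc, with $P$ removed, we attach a \emph{flap} $\{v\geq0\}$ carrying
\begin{equation}\label{eq:flap}
g'=e^{2s'(y)}\big(dy^2+\nu(y)^2dv^2\big),\qquad \Phi'=\Phi'(y),
\end{equation}
where $s'(y)$ and $\Phi'(y)$ are the values on the arc. The curvature of~\eqref{eq:flap} is $-e^{-2s'}\big(s'_{yy}+(\nu_{yy}+s'_y\nu_y)/\nu\big)$, which is at least that of $Q'$ on the arc. The energy density of $\Phi'$ is no larger than on the arc. So~\eqref{eq:constraint} holds on the flaps.

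Let $\cT$ be the union of $Q'\setminus\{P\}$ and the three flaps, which we call the left, south-right and north-right flap. Its interior $\cT^\circ$ is a disc, and the axes extend to two boundary lines. The seams are geodesics for both $dx^2+dy^2$ and $dy^2+\nu^2dv^2$, so in Fermi coordinates these metrics join to a $C^{1,1}$ metric, even across the axes. The functions $y$ and $s'-\log\sin y$ have zero normal derivative on both sides of a seam, so they are $C^{1,1}$ too.

Isothermal coordinates now make $\cT$ a bordered Riemann surface, on which $\Phi'$ is locally Lipschitz off the axes and~\eqref{eq:constraint} holds weakly. In a holomorphic coordinate that is real on an axis, \eqref{eq:axis} and~\eqref{eq:cone} persist. The length density of $g'$ is there the imaginary part of the coordinate times a positive Lipschitz function.

We extend $d_S$ to the flaps independently of $v$. It is $1$-Lipschitz, and equals $0$ on the southern and $L$ on the northern axis. Across the left, south-right and north-right flap it is an arc length parameter, with range $[0,L]$, $[0,T_*)$ and $[L,T_*)$ respectively.

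\subsection{A chart adapted to the distance.}
For $T>L$, consider the slit strip
\[
D=\big(\R\times(0,T)\big)\setminus\big((-\infty,0]\times\{L\}\big),
\]
with coordinates $(u,\zeta)$.

\begin{lemma}\label{le:chart}
For every $\ep>0$ there are $T\in(L,T_*)$, a continuous function $w$ on $[0,T]$, and an orientation preserving diffeomorphism $\Theta$ of $D$ onto an open subset of $\cT^\circ$, with the following properties.
\begin{itemize}
\item[(a)] $\Theta$ maps the lower edge onto the southern axis and the two banks of the slit onto the northern axis. It is holomorphic near the tip of the slit. At the other points of these lines it is conformal and extends smoothly by reflection.
\item[(b)] The complex structure of $\cT$ has the $(1,0)$-form $du+\tau\,d\zeta$, where $\tau$ is Lipschitz on $\R\times[0,T]$ and takes values in a compact subset of the upper half-plane.
\item[(c)] We have $w(\zeta)|d\zeta|_{g'}\leq1$, $\int_0^Lw\geq L-\ep$ and $\int_L^Tw\geq T_*-L-\ep$. The function $w$ is smooth and positive off $\{0,L\}$, is a multiple of the distance to $\{0,L\}$ near this set, and is constant near $T$.
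\end{itemize}
\end{lemma}

\begin{proof}
Let $\ep_1>0$ be small. By mollification there is a smooth function $z$ on $\cT^\circ$ with $|z-d_S|<\ep_1$ and $|dz|_{g'}\leq1+\ep_1$, which equals $d_S$ where $v\geq1$. Consider the values in $(0,T_*)$ at distance at least $2\ep_1$ from $\{0,L,T_*\}$. Their preimage is the union of a compact set and of product ends. By Sard's theorem, finitely many disjoint compact intervals $I_k$ of regular values cover them up to measure $\ep_1$. Let $T$ be the largest endpoint.

A level set over $I_k$ has exactly two ends, hence exactly one non-compact component. It runs to the south-right flap, from the left flap if the value is below $L$ and from the north-right flap otherwise. The flow of $\nabla z/|\nabla z|^2$ shows that these components form a product band. Define $\Theta$ on $\R\times I_k$ as a diffeomorphism onto this band with $z\circ\Theta=\zeta$, and with $v=|u|$ for large $|u|$.

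The ends of the bands and of the axes occur in the same cyclic order in $\cT$ and in $D$. So the complementary regions below the last band correspond to each other, and each is a disc. On the three ends we extend $\Theta$ in the form $v=|u|$, $y=y(\zeta)$, and on collars of the lower edge and the slit we define it so that (a) holds. What is left are compact discs, on which $\Theta$ is given near the boundary. It extends over them, because an orientation preserving diffeomorphism of the circle extends to the disc.

Property (b) follows from the product form at infinity, since $\tau=i$ on both banks and near the tip. On the bands $|d\zeta|_{g'}\leq1+\ep_1$. Everywhere $|d\zeta|_{g'}\leq C/{\rm dist}(\zeta,\{0,L\})$, because the length density vanishes only to first order on the axes. Taking $w=(1+\ep_1)^{-1}$ on most of each $I_k$, and $w$ small enough outside these intervals, we obtain (c).
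\end{proof}

\subsection{A Riemann--Hilbert problem.}\label{sub:RH}
We now define a function $h$ on $\pa Q$. Set $h=0$ on $\Gamma_S$ and $h=L$ on $\Gamma_N$. Along $\Sigma_1$ let $h$ increase from $0$ to $L$. Along $\Sigma_2$ let it increase from $0$ to $T$ and then decrease to $L$. On each horizon we require $w(h)|dh/d\sigma|$ to be constant, where $\sigma$ is $g$-arc length. By Lemma~\ref{le:chart}-(c), and since $2T_*-L=L_2'$, the constant on $\Sigma_j$ is at least $(L_j'-3\ep)/L_j$.

Near a corner, $h$ differs from its corner value by a multiple of the square root of the arc length from the corner. This difference is a smooth odd function of the flat distance to the axis, with non-zero derivative.

Two singular points remain on $\Sigma_2$: a signed square root where $h$ crosses $L$, and a kink at the maximum. On intervals of length $\ep_2$ around them, we replace $h$ by rescaled copies of fixed smooth profiles. The first has positive derivative and the second a single non-degenerate maximum. By homogeneity, the integral of $\log(w(h)|dh/d\sigma|)$ changes by $O(\ep_2)$. So we may assume that $h$ is smooth on the horizons, that $0\leq h<T$, and that
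\begin{equation}\label{eq:bdry}
\int_{\Sigma_j}\log\Big(w(h)\Big|\frac{dh}{d\sigma}\Big|\Big)\,d\sigma\ \geq\ L_j\log\frac{L_j'-3\ep}{L_j}-\ep .
\end{equation}

\begin{proposition}\label{prop:RH}
There is a smooth immersion $f:Q\to\cT$, holomorphic and injective on $Q^\circ$, such that $\zeta\circ f=h$ on $\pa Q$. The preimages of the southern and northern axis are $\Gamma_S$ and $\Gamma_N$.
\end{proposition}

\begin{proof}
We look for $f=\Theta\circ\Psi$ with $\Psi=u+ih$. Writing $\tau=\tau_1+i\tau_2$, holomorphicity means
\begin{equation}\label{eq:CR}
(-u_y,\,u_x)=(\tau_2h_x+\tau_1h_y,\ \tau_2h_y-\tau_1h_x),\qquad\tau=\tau(\Psi).
\end{equation}

\emph{Existence.} We use the classical fixed point scheme for quasilinear Beltrami systems. Evaluate $\tau$ on a given continuous map $Q\to\R\times[0,T]$. The condition that the right-hand side of~\eqref{eq:CR} be divergence free is then a linear uniformly elliptic equation for $h$. It has a unique solution with our boundary values, and $0\leq h\leq T$. Define $u$ by~\eqref{eq:CR} and
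\begin{equation}\label{eq:norm}
\max_{\Gamma_N}u=0 .
\end{equation}
By Meyers' estimate~\cite{Mey}, $u+ih$ is bounded in $W^{1,p}(Q)$ for some $p>2$, independently of the given map. It depends continuously on that map, by uniqueness. Schauder's theorem provides a H\"older continuous solution $\Psi$ of~\eqref{eq:CR}, \eqref{eq:norm}.

\emph{Injectivity.} By~\eqref{eq:CR}, $\Psi$ is quasiregular. By the Sto\"{\i}low factorization~\cite{AIM} we have $\Psi=\Psi_0\circ\Psi_1$, where $\Psi_1$ is a quasiconformal homeomorphism of $Q^\circ$ onto the strip $\{|{\rm Re}\,z|<1\}$ and $\Psi_0$ is holomorphic. The map $\Psi_1$ extends to the boundary. We may assume that it sends a point of $\Gamma_S$ to $-i\infty$ and the maximum point of $h|_{\pa Q}$ to $+i\infty$. Then $\Gamma_N$ is sent into the left boundary line.

The bounded harmonic function ${\rm Im}\,\Psi_0$ is nondecreasing, and not constant, along both boundary lines. Hence ${\rm Re}\,\Psi_0'>0$ in the strip. Integrating along segments, we get
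\begin{equation}\label{eq:mono}
{\rm Re}\,\frac{\Psi_0(z_0)-\Psi_0(z_1)}{z_0-z_1}>0
\end{equation}
for distinct $z_0,z_1$ not on the same boundary line. So $\Psi$ is injective on $Q^\circ$.

Now let $z_1$ correspond to a point where~\eqref{eq:norm} is attained, so that $\Psi_0(z_1)=iL$. If $z_0$ is not on the left line and ${\rm Im}\,\Psi_0(z_0)=L$, then~\eqref{eq:mono} gives ${\rm Re}\,\Psi_0(z_0)>0$. Thus only $\Gamma_N$ is mapped to the slit. In particular $\Psi(Q^\circ)\subset D$, and $f$ is well defined.

\emph{Regularity.} A small connected neighbourhood in $Q^\circ$ of a point of $\Gamma_N$ with $u<0$ is mapped to one side of the slit. So $f$ is continuous on $Q$ and maps axes to axes. By Schwarz reflection it is holomorphic across the open horizontal sides. Its derivative does not vanish there, because the interior is mapped to the interior.

Reflect $u$ evenly across $\Gamma_S$ and $\Gamma_N$, and reflect $h$, respectively $h-L$, oddly. Since $\tau(\Psi)=i$ on these sides, the reflected coefficients are H\"older continuous. So $\Psi\in C^{1,\alpha}(Q)$ by the Schauder estimates. On $\Gamma_N$ we have $u_x=h_y$, which is positive at the left corner and negative at the right one. By~\eqref{eq:norm}, neither corner is mapped to the tip.

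Near every point of the reflected horizons, $\Psi$ therefore solves~\eqref{eq:CR} with a smooth function $\tau$ and smooth Dirichlet data for $h$. By bootstrapping it is smooth. Finally, $\nabla h\neq0$ on the horizons, since $h_y\neq0$ except at the maximum, where Hopf's lemma applies.
\end{proof}

\subsection{The inequality.}\label{sub:ineq}
Define $e^{2\tilde s}(dx^2+dy^2)=f^*g'$ and $\tilde\Phi=\Phi'\circ f$. By Proposition~\ref{prop:RH} and the properties of $\cT$, this is a competitor with the constants $\beta_S',\beta_N'$. Lemma~\ref{le:chart}-(c) gives $e^{\tilde s}\geq w(h)|h_y|$ on the horizons, that is, $e^\delta\geq w(h)|dh/d\sigma|$. Since $|\nabla\rho|\,dy=\kappa_j\,d\sigma$ on $\Sigma_j$, Proposition~\ref{prop:int} and~\eqref{eq:bdry} yield
\begin{equation}\label{eq:final}
\sum_{j=1}^2\mu_j\log\frac{L_j'}{L_j}+\int_Q\rho\,\cG\ \leq\ \mu_S\log\frac{\beta_S'}{\beta_S}+\mu_N\log\frac{\beta_N'}{\beta_N}+O(\ep).
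\end{equation}

If $L_1'=L_2'$, we take for $\cT$ the flap~\eqref{eq:flap} over $\Sigma_1'$ with $v\in\R$. With $d\zeta=dy/\nu$ its metric is $w(\zeta)^2(dv^2+d\zeta^2)$, and $\int w\,d\zeta=L$. Let $h$ be the harmonic function on $Q$ which is constant on the axes and satisfies $\int_0^hw=\sigma L/L_j$ on $\Sigma_j$. It extends smoothly by reflection, and $h_y>0$ by the maximum principle. The holomorphic function $f$ with imaginary part $h$ has ${\rm Re}\,f'>0$, so it is an embedding. It gives~\eqref{eq:final} with $\ep=0$.

Since $\cG\geq0$, Theorem~\ref{thm:conf}-(ii) is proved. Lemma~\ref{le:flux} is now available.

\subsection{Rigidity.}
\emph{Step 1: the case $\cG\equiv0$.} Suppose that $\cG\equiv0$ for a smooth pair $(\tilde s,\tilde\Phi)$ on $Q^\circ$. Then both terms of $\mathcal E$ are affine in $t$. The second variation of the energy gives $\nabla V=0$ and ${\rm Rm}(d\Phi,V)=0$. Here we use that, in $\cN$, two vectors spanning a plane of zero curvature commute. Moreover $\log U$ is affine along each geodesic $\Phi_t$, and $\varkappa=0$.

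Let $Z$ be the Killing field of $\cN$ with $Z=V$ and $\nabla Z=0$ at one point of the image of $\Phi$. The pairs $(Z,\nabla Z)$ and $(V,0)$ solve the same Killing transport equations along $\Phi$, so they agree everywhere. Hence $\tilde\Phi$ is the image of $\Phi$ under a transvection along a geodesic with constant potentials. Since $\varkappa=0$, the two pairs differ by a gauge change.

\emph{Step 2: $\cK$ is a Nariai limit.} Take $\cS$ as the solution and $\cK$ as the data. Then $\nu\equiv1$, and $\cT$ is $\cK$ extended to $x\in\R$. Equality in~\eqref{eq:main} gives $\cG\equiv0$. So, after a gauge change, $f$ identifies $(Q^\circ,g,\Phi)$ with an open subset of $\cT$.

Both $\rho$ and $\rho_0(y)$ satisfy the last equation of~\eqref{eq:sys}. Near a point with $\Phi_y\neq0$, the ratio $\rho/\rho_0$ therefore depends on $x$ only. Then $\Delta_g\rho=-2U\rho$ gives $\rho=C\sin(\pi(x-x_0)/\ell')\rho_0(y)$, where $\ell'$ is the width of the model rectangle $Q'$. This holds on all of $f(Q^\circ)$, because solutions of the Hessian equation are determined by their $1$-jet at a point. After a translation, $f$ maps $Q^\circ$ into $Q'^\circ$ and $\rho$ is a multiple of $\rho'\circ f$. As $\rho$ vanishes on $\pa Q$, the map $f:Q^\circ\to Q'^\circ$ is proper, hence onto.

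\emph{Step 3: the other models have rank two.} Let $r_-<r_+$. We claim that $d\Phi$ has rank two almost everywhere on $\cK$, unless $n=3$ and $a=e=0$. By analyticity it suffices to find one such point.

If $n=4$, then $H_{22}$ is not constant along $\Gamma_S$, while $H_{11}\asymp y^2$. If $n=3$, then on the equator $X_\vartheta=0$ and $X_r\not\equiv0$. For $e\neq0$, the potential $\psi$ of~\eqref{eq:KN} is a multiple of $(r^2+a^2)\cos\vartheta/W$ plus a constant, so $\psi_\vartheta\neq0$ there. For $e=0$, $Y_\vartheta$ is a non-zero multiple of $\omega_r$, and on the equator
\[
\omega=a+\frac{2ma}{\Xi r(r^2+a^2)+2ma^2}.
\]
This proves the claim. In the remaining case, which is Schwarzschild--de Sitter, we have $X=r^2\sin^2\vartheta$ and $|d\log X|_q^2=4/X-4-8m/r^3$ before rescaling. So the map $(X,|d\log X|_q)$ has rank two almost everywhere.

\emph{Step 4: passage to the limit.} Take now $\cK$ as the solution and $\cS$ as the data. By~\eqref{eq:final} there are injective holomorphic maps $f_k:Q^\circ\to\cT^\circ$ with $\int\rho\,\cG_k\to0$, and we may assume $\cG_k\to0$ almost everywhere. Since $Ug=\Lambda q$, inequality~\eqref{eq:gap} gives
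\[
f_k^*q'\to q,\qquad(\Phi'\circ f_k)^*G\to\Phi^*G\qquad\text{almost everywhere}.
\]

We claim that for almost every $z$, the point $f_k(z)$ lies outside the flaps for large $k$. On the flaps $d\Phi'$ has rank at most one, so this is clear except for Schwarzschild--de Sitter. In that case all potentials vanish by Lemma~\ref{le:flux}, and $\cG_k\geq\frac14|d\log(X'\circ f_k/X)|^2$. By the Poincar\'e inequality, along a subsequence and for suitable constants $c_k$,
\[
\big(e^{-c_k}X',\ |d\log X'|_{q'}\big)\circ f_k\longrightarrow\big(X,\ |d\log X|_q\big)\qquad\text{almost everywhere}.
\]
The $c_k$ are bounded, because $X'$ is bounded and $|d\log X'|_{q'}\to\infty$ as $X'\to0$. So we may assume that they converge. On the flaps, $(X',|d\log X'|_{q'})$ ranges in a closed null subset of $(0,\infty)\times\R$. The claim now follows from Step~3. In particular, the case $L_1'=L_2'$ does not occur.

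By Egorov's theorem and injectivity, there is a compact set $C\subset Q^\circ$ such that, for large $k$, $f_k(C)$ lies in $Q'$ and has $q'$-area bounded below. Thus $f_k(C)$ meets a fixed compact subset of $Q'^\circ$. The surface $\cT^\circ$ is hyperbolic, so by Montel's theorem a subsequence converges locally uniformly to a holomorphic map $f$ with $f(Q^\circ)\subset Q'$ and $f^*q'=q$. This map is injective by Hurwitz's theorem. It is open, so it takes values in $Q'^\circ$, and the pair it pulls back has $\cG\equiv0$.

By Step~1, after a gauge change $f^*g'=g$ and $\Phi'\circ f=\Phi$. Then $\rho$ and $\tilde\rho=\rho'\circ f$ satisfy~\eqref{eq:sys} with the same $g$ and $\Phi$. The Hessian equation shows that $\rho\nabla\tilde\rho-\tilde\rho\nabla\rho$ is a Killing field of $g$, and the last equation shows that it lies in the kernel of $d\Phi$. It therefore also preserves $|d\log X|_q$, and it vanishes by Step~3. So $\tilde\rho$ is a constant multiple of $\rho$. As in Step~2, $f$ is proper and hence onto. This proves Theorem~\ref{thm:conf}-(iii). \qed

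\begin{thebibliography}{99}

\bibitem{AIM} K.~Astala, T.~Iwaniec, G.~Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton Univ. Press, 2009.

\bibitem{BoMa} I.~Booth, R.~Mann, \emph{Cosmological pair production of charged and rotating black holes}, Nucl. Phys. B 539 (1999).

\bibitem{BCM} S.~Borghini, P.~T.~Chru\'sciel, L.~Mazzieri, \emph{On the uniqueness of Schwarzschild--de Sitter spacetime}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{BM} S.~Borghini, L.~Mazzieri, \emph{Monotonicity formulas for static metrics with non-zero cosmological constant}, arXiv preprint, 2016.

\bibitem{BGH} W.~Boucher, G.~W.~Gibbons, G.~T.~Horowitz, \emph{Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D 30 (1984).

\bibitem{Bre} S.~Brendle, \emph{Constant mean curvature surfaces in warped product manifolds}, Publ. Math. IH\'ES 117 (2013).

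\bibitem{BMN} S.~Brendle, F.~C.~Marques, A.~Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. 185 (2011).

\bibitem{BL} K.~Broder, R.~A.~Lafuente, \emph{$T^2$-invariant Einstein metrics on closed $4$-manifolds}, arXiv:2610.18219.

\bibitem{BK} E.~T.~Bryden, M.~A.~Khuri, \emph{The area-angular momentum-charge inequality for black holes with positive cosmological constant}, arXiv:1611.10287.

\bibitem{Carter} B.~Carter, \emph{Black hole equilibrium states}, in Black Holes (Les Houches 1972), Gordon and Breach, 1973.

\bibitem{CC} P.~T.~Chru\'sciel, J.~L.~Costa, \emph{Mass, angular-momentum and charge inequalities for axisymmetric initial data}, Class. Quantum Grav. 26 (2009).

\bibitem{CCH} P.~T.~Chru\'sciel, J.~L.~Costa, M.~Heusler, \emph{Stationary black holes: uniqueness and beyond}, Living Rev. Relativ. 15 (2012).

\bibitem{CN} P.~T.~Chru\'sciel, L.~Nguyen, \emph{A lower bound for the mass of axisymmetric connected black hole data sets}, Class. Quantum Grav. 28 (2011).

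\bibitem{Fang} A.~J.~Fang, \emph{On the uniqueness of Kerr--de Sitter spacetimes}, arXiv:2509.05789.

\bibitem{GRS} M.~E.~Gabach Cl\'ement, M.~Reiris, W.~Simon, \emph{The area-angular momentum inequality for black holes in cosmological spacetimes}, arXiv:1501.07243.

\bibitem{Gal} G.~J.~Galloway, \emph{On the topology of black holes}, Comm. Math. Phys. 151 (1993).

\bibitem{HHT} S.~W.~Hawking, C.~J.~Hunter, M.~M.~Taylor-Robinson, \emph{Rotation and the AdS/CFT correspondence}, Phys. Rev. D 59 (1999).

\bibitem{Hintz} P.~Hintz, \emph{Uniqueness of Kerr--Newman--de Sitter black holes with small angular momenta}, arXiv:1702.05239.

\bibitem{KSW} M.~Khuri, B.~Sokolowsky, G.~Weinstein, \emph{A Penrose-type inequality with angular momentum and charge for axisymmetric initial data}, Gen. Relativ. Gravit. 51 (2019).

\bibitem{LR} P.~G.~LeFloch, L.~Rozoy, \emph{Existence of static axisymmetric solutions to the Einstein equations}, arXiv:2610.34555.

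\bibitem{Maison} D.~Maison, \emph{Ehlers--Harrison-type transformations for Jordan's extended theory of gravitation}, Gen. Relativ. Gravit. 10 (1979).

\bibitem{McC} S.~McCormick, \emph{Static systems with many black holes and positive cosmological constant}, arXiv:2612.13691.

\bibitem{Mey} N.~G.~Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem{MI} Y.~Morisawa, D.~Ida, \emph{Boundary value problem for five-dimensional stationary rotating black holes}, Phys. Rev. D 69 (2004).

\bibitem{OA} OpenAI, \emph{The Kerr--Newman Penrose inequality for axisymmetric electrovacuum exteriors}, preprint, 2026, github.com/openai/math.

\bibitem{SZ} R.~Schoen, X.~Zhou, \emph{Convexity of reduced energy and mass angular momentum inequalities}, arXiv:1209.0019.

\end{thebibliography}

\end{document}
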